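\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem*{theorem*}{Theorem}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Example}[Theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Hn}{\mathbb H^n}
\newcommand{\Lop}{\mathcal L}
\newcommand{\J}{\mathcal J}
\newcommand{\K}{\mathcal K}
\newcommand{\e}{\epsilon}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator*{\osc}{osc}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title[Sharp expansions at characteristic points]{Sharp second order expansions at characteristic boundary points in the Heisenberg group}
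\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study non-divergence form subelliptic equations in the Heisenberg group near a characteristic boundary point. In the half-space $\{t>0\}$, Abedin and Tralli obtained an expansion of order $2+\alpha$, for some $\alpha>0$, when the ellipticity ratio is close to one and the source term is bounded by $|x|^2$. We find the optimal $\alpha$ for the sub-Laplacian. It is determined by a non-real root of an explicit equation, it is less than one, and it is attained. We also prove the expansion for bounded measurable coefficients with arbitrary ellipticity ratio, under sharp Dini conditions on the source term, the boundary values and the domain, and we characterize the curved characteristic points at which it holds.
\end{abstract}

\maketitle

\section{Introduction}

A theorem of Krylov \cite{K} says that a solution of a uniformly elliptic equation in non-divergence form which vanishes on a flat piece of boundary has a H\"older continuous normal derivative there, even if the coefficients are only measurable. Differentiability persists on convex domains, as shown by Li and Wang \cite{LW}, and under pointwise Dini conditions on the boundary; see \cite{HLZ} and its references.

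This paper concerns the corresponding questions for the operators
\begin{equation}\label{operator}
\Lop_A=\sum_{i,j=1}^{2n}a_{ij}(z)X_iX_j,\qquad 0<\lambda\mathbb I_{2n}\le A(z)=A(z)^T\le\Lambda\mathbb I_{2n},
\end{equation}
where $X_1,\dots,X_{2n}$ are the horizontal vector fields of the Heisenberg group $\Hn$. We write $z=(x,t)\in\R^{2n}\times\R$ and $\rho=(|x|^4+t^2)^{1/4}$. No regularity of $A$ is assumed.

For regular coefficients, Schauder theory is available at non-characteristic boundary points \cite{J1,BCC,BGM}. At characteristic points the picture is different. Jerison \cite{J2} showed that for the sub-Laplacian $\Delta_X$ the paraboloids $\{t>M|x|^2\}$ act as cones, and that regularity at the vertex is governed by the degrees of the homogeneous solutions. For rough coefficients, interior Harnack inequalities were proved in \cite{GT,T} for ellipticity ratios close to one, and in \cite{AGT} under a continuity assumption.

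The closest earlier result is due to Abedin and Tralli \cite[Theorem 6.7]{AT}. They consider solutions of $\Lop_Au=f$ in $\Hn_+=\{t>0\}$ which vanish on $\{t=0\}$ near the origin. Assuming
\begin{equation}\label{AThyp}
\frac\Lambda\lambda<\frac{2n+5}{2n+3}\qquad\text{and}\qquad |f|\le C|x|^2,
\end{equation}
they prove that for some unspecified $\alpha\in(0,1)$
\begin{equation}\label{ATest}
|u(z)-\partial_tu(0)\,t|\le C\rho(z)^{2+\alpha}.
\end{equation}
The first hypothesis in \eqref{AThyp} is the Cordes--Landis condition. Perturbations of the half-space are left in \cite{AT} for future work.

\subsection{Main Results}
Our first result identifies the best exponent in \eqref{ATest} for the sub-Laplacian. Consider the equation
\begin{equation}\label{root}
\cos\frac{\pi k}2+iR(k)\sin\frac{\pi k}2=0,\qquad
R(k):=\frac{\Gamma(\frac{k+2}2)\,\Gamma(\frac{k+n+1}2)}{\Gamma(\frac{k+1}2)\,\Gamma(\frac{k+n+2}2)}.
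\end{equation}
We show that it has exactly one root $k_n$ in the strip $0\le\re k\le1$, that this root is not real, and that
\begin{equation}\label{alphan}
\alpha_n:=2\re k_n-1\qquad\text{satisfies}\qquad \sqrt{n^2-1}-n+1<\alpha_n<1.
\end{equation}
For $n=2$ the equation reads $e^{-i\pi k}+2k+3=0$. Numerically, $\alpha_1\approx0.80$ and $\alpha_2\approx0.87$; these values are not used in the proofs.

\begin{theorem*}[Theorem \ref{thm:sharp} in the half-space]
Let $\alpha_n<\beta\le1$ and $B_1^+=\{\rho<1,\ t>0\}$. Suppose $u\in C^2(B_1^+)\cap C(\overline{B_1^+})$ vanishes on $\{t=0\}$ and satisfies $|u|\le1$ and $|\Delta_Xu|\le\rho^\beta$. Then
\[
|u(z)-\partial_tu(0)\,t|\le C(n,\beta)\,\rho(z)^{2+\alpha_n}\qquad\text{in }B_1^+.
\]
The estimate is false for every larger exponent, even when $\Delta_Xu=0$.
\end{theorem*}

Our second set of results concerns all the operators \eqref{operator} and curved boundaries. Up to an isometry of $\Hn$, a $C^2$ domain is approximated near a characteristic point by
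\begin{equation}\label{model}
\Gamma_H:=\{h>0\},\qquad h(x,t):=t-\tfrac12\langle Hx,x\rangle,
\end{equation}
for some symmetric matrix $H$. Let $\mathcal M^-(H)=\min\tr(AH)$, the minimum being taken over $\lambda\mathbb I_{2n}\le A\le\Lambda\mathbb I_{2n}$. We allow any open set which approaches $\Gamma_H$ at a Dini rate, together with Dini source terms and boundary values (Definition \ref{def:adm}). For \emph{arbitrary} $\Lambda/\lambda$ we prove the following.
\begin{enumerate}
\item[(i)] If $\mathcal M^-(H)\ge0$, then $u=ah+o(\rho^2)$ for some $a\in\R$ (Theorem \ref{thm:main}).
\item[(ii)] If $H=0$ or $\mathcal M^-(H)>0$, the remainder has an explicit modulus, which is $O(\rho^{2+\alpha})$ for H\"older data (Theorem \ref{thm:main}).
\item[(iii)] When $\lambda<\Lambda$, the conditions on $H$ in (i) and (ii) are also necessary (Corollary \ref{cor:iff}).
\item[(iv)] The Dini condition cannot be relaxed for the source term, for the boundary values, or for the domain (Example \ref{ex:dini}).
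\end{enumerate}
In particular, \eqref{ATest} holds without the Cordes--Landis condition, and with $|f|\le C\rho^\beta$ for any $\beta>0$ in place of $|f|\le C|x|^2$. The characteristic point need not be isolated. We do not determine the best exponent in (ii) when $\lambda<\Lambda$. Example \ref{ex:ratio} shows that it is at most $C\lambda/\Lambda$ if $H=0$ and $n\ge2$.

\subsection{Outline of the Paper}
Section \ref{sec:prelim} fixes notation and lists the known facts that we use. Section \ref{sec:growth} proves an auxiliary interior growth lemma, which replaces \cite[Theorem 3.3]{AT}. Section \ref{sec:exp} constructs a polynomial barrier for $\Gamma_H$ and proves (i)--(iv). Section \ref{sec:sharp} determines the optimal exponent for the sub-Laplacian.

\section{Setup and Preliminaries}\label{sec:prelim}

We follow the conventions of \cite{AT}. With $\J=\left(\begin{smallmatrix}0&-\mathbb I_n\\ \mathbb I_n&0\end{smallmatrix}\right)$, the group law, dilations and left-invariant vector fields are
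\[
(x,t)\circ(\xi,\tau)=(x+\xi,t+\tau+2\langle\J x,\xi\rangle),\quad \delta_r(x,t)=(rx,r^2t),\quad X_j=\partial_{x_j}+2(\J x)_j\partial_t.
\]
The balls of the metric $d(z,\zeta)=\rho(z^{-1}\circ\zeta)$ are denoted $B_r(z)$. We put $B_r=B_r(0)$ and $B_r^+=B_r\cap\Hn_+$. One has $|B_r(z)|=r^Q|B_1|$ with $Q=2n+2$. We write $\nabla_X$ for the horizontal gradient and $D_X^2$ for the symmetrized horizontal Hessian, so that $\Lop_A=\tr(AD_X^2\,\cdot\,)$. Direct computation gives
\begin{equation}\label{radial}
|\nabla_XG(\rho)|=|G'|\frac{|x|}\rho,\qquad |D_X^2G(\rho)|\le C\Big(|G''|+\frac{|G'|}\rho\Big)\frac{|x|^2}{\rho^2}.
\end{equation}

Let $M_n(\lambda,\Lambda)$ be the set of matrices allowed in \eqref{operator}. The class of operators $\Lop_A$ is invariant under left translations and dilations, and we keep the symbol $\Lop_A$ for a rescaled operator. A constant is \emph{structural} if it depends only on $n,\lambda,\Lambda$.

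Since $\Lop_A|x|^2\ge4n\lambda$, the maximum principle takes the following form. If $D\subset B_r$ is open, $v\in C^2(D)\cap C(\overline D)$, and $\Lop_Av\ge-F$ with a constant $F\ge0$, then
\begin{equation}\label{MP}
\sup_Dv\le\sup_{\partial D}v+\frac{Fr^2}{4n\lambda}.
\end{equation}

We use three known facts about constant matrices $A\in M_n(\lambda,\Lambda)$, for which $\Lop_A$ is hypoelliptic.
\begin{enumerate}
\item[(F1)] The operator $-\Lop_A$ has a fundamental solution $\mathcal G_A$ with $|X_{i_1}\cdots X_{i_j}\mathcal G_A|\le C_j\rho^{2-Q-j}$ for $j\ge0$, where $C_j$ depends only on $j,n,\lambda,\Lambda$. This follows by integrating in time the uniform Gaussian bounds of \cite{BLU}.
\item[(F2)] The Dirichlet problem for $\Lop_A$ with continuous data is solvable in a bounded open set whose complement contains a truncated open dilation cone with vertex at each boundary point \cite{HH}. By Taylor's formula, this covers $B_r\cap\{t>\psi(x)\}$ for $\psi\in C^2$.
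\item[(F3)] If $u\in C(\overline{B_1^+})$ is $\Delta_X$-harmonic in $B_1^+$ and vanishes on $\{t=0\}$, then $|u|\le Ct\sup|u|$ in $B_{1/4}^+$ \cite[Corollary 6.3]{AT}.
\end{enumerate}

Finally, positivity spreads from a ball in the usual way.

\begin{Lemma}\label{lem:spread}
Let $U$ be open and connected, $K\subset U$ compact, and $\varrho>0$. Suppose $v\in C^2(U)$, $v\ge0$, $\Lop_Av\le0$, and $v\ge1$ on a ball $B_\varrho(z)\subset U$ with $z\in K$. Then $v\ge c$ on $K$, where $c>0$ depends only on $n,\lambda,\Lambda,U,K,\varrho$.
\end{Lemma}

\begin{proof}
By \cite[Lemma 2.1]{AT}, $\Lop_A\rho^{-\gamma}\ge0$ away from $0$ for $\gamma=(Q+1)\Lambda/\lambda-3$. If $B_{4r}(y)\Subset U$, comparison with a multiple of $d(y,\cdot)^{-\gamma}-(4r)^{-\gamma}$ gives $\inf_{B_{2r}(y)}v\ge c\inf_{B_r(y)}v$. Iterate this along a chain of small balls.
\end{proof}

\section{A Growth Lemma for Arbitrary Ellipticity Ratio}\label{sec:growth}

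As in Fabes and Stroock \cite{FS}, we derive the growth lemma from the fact that Green measures cannot concentrate on small sets. We prove this fact by freezing the average of $A$ with respect to the measure itself and summing the errors with a square function. The first idea is in the spirit of De Philippis and Rindler \cite{DR}, and the second of Fefferman, Kenig and Pipher \cite{FKP}. Hao and Zhang \cite{HZ} recently used a square function of averaged coefficients to bound densities for kinetic equations. Their argument relies on a Gaussian regularization, in place of which we use (F1).

\begin{Proposition}\label{prop:entropy}
Let $m\in C_c^\infty(\Hn)$ be non-negative with $\int m=1$. Let $M$ be a smooth symmetric matrix field with $\lambda m\mathbb I_{2n}\le M\le\Lambda m\mathbb I_{2n}$, and put $\nu=\sum X_iX_jM_{ij}$. Then, with $C$ structural,
\[
\int m\log m\le C(1+\|\nu\|_{L^1}).
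\]
\end{Proposition}

\begin{proof}
Write $d\mu=m\,dz$, $A=M/m$ on $\{m>0\}$, and $\eta_{z,r}(\zeta)=r^{-Q}\eta(\delta_{1/r}(z^{-1}\circ\zeta))$. Fix an even $\phi\in C_c^\infty(B_1)$ with $\phi\ge0$, $\int\phi=1$ and $\phi>0$ on $\overline{B_{1/2}}$. Set
\[
m_r(z)=\int\phi_{z,r}\,d\mu,\qquad w_r=r\int_r^\infty m_s\frac{ds}{s^2}.
\]
The function $w_r$ is smooth and positive, and
\begin{equation}\label{w}
\int w_r=\int m_r=1,\qquad w_r\ge\frac rsw_s\ \ (s\ge r),\qquad r^{-Q}\mu(B_{6r}(z))\le Cw_r(z).
\end{equation}
Let $A_{z,r}=m_{2r}(z)^{-1}\int\phi_{z,2r}A\,d\mu\in M_n(\lambda,\Lambda)$, with $A_{z,r}=\lambda\mathbb I_{2n}$ if $m_{2r}(z)=0$. Define
\[
a_r(z)=\sup_\eta\Big|\int\eta_{z,r}\,d\mu\Big|,\qquad b_r(z)=\sup_\chi\Big|\int\chi_{z,r}(A-A_{z,r})\,d\mu\Big|,
\]
where $\eta,\chi\in C_c^\infty(B_1)$ satisfy $\int\eta=0$, $\|\eta\|_{C^3}\le1$ and $\|\chi\|_{C^1}\le1$.

\smallskip
\emph{Step 1.} With $p=(z,r)\in\Hn\times(0,\infty)$ and $dp=dz\,dr/r$, we claim that
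\begin{equation}\label{bessel}
\int\frac{b_r(z)^2}{w_r(z)}\,dp\le C.
\end{equation}
Using a countable dense family, choose $\chi=\chi^p$ measurably in $p$ so that it attains at least half of $b_r(z)$. Put
\[
\psi^p=\chi_{z,r}-\frac{\int\chi_{z,r}\,d\mu}{m_{2r}(z)}\,\phi_{z,2r},
\]
and $\psi^p=0$ if $m_{2r}(z)=0$. The quotient is bounded. Hence $\psi^p$ is supported in $B_{2r}(z)$, is bounded by $Cr^{-Q}$, and has $d$-Lipschitz constant at most $Cr^{-Q-1}$. Also $\int\psi^pd\mu=0$ and $b_r(z)\le2|\int\psi^pA\,d\mu|$.

Let $G(p,p')=|\int\psi^p\psi^{p'}d\mu|$. For $r'\le r$, the cancellation of $\psi^{p'}$ gives
\[
G(p,p')\le C\,\frac{r'}r\,\frac{\mu(B_{2r'}(z'))}{(rr')^Q}\,\mathbf 1_{\{d(z,z')<4r\}}.
\]
Integrating this bound, and the symmetric one for $r'\ge r$, we get $\int G(p,p')\,dp'\le Cw_r(z)$ from \eqref{w}. For bounded, compactly supported $c(p)$ it follows that
\[
\Big\|\int c(p)\psi^p\,dp\Big\|_{L^2(\mu)}^2\le\iint c(p)^2G(p,p')\,dp'\,dp\le C\int c(p)^2w_r(z)\,dp.
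\]
By duality, $\int|\int\psi^pg\,d\mu|^2w_r(z)^{-1}dp\le C\|g\|^2_{L^2(\mu)}$. Taking for $g$ the entries of $A$ proves \eqref{bessel}.

\smallskip
\emph{Step 2.} There is a structural $C_0$ such that, for $0<\theta\le1/8$,
\begin{equation}\label{decay}
a_{\theta r}\le C_0\theta a_r+C_\theta(b_r+e_r),\qquad e_r(z):=r^{2-Q}\int_{B_r(z)}|\nu|.
\end{equation}
By invariance, take $z=0$ and $r=1$, and put $A_0=A_{0,1}$. For $\eta$ as in the definition of $a_r$, let
\[
\varphi(\zeta)=-\int\eta_{0,\theta}(y)\,\mathcal G_{A_0}(y^{-1}\circ\zeta)\,dy,
\]
so that $\Lop_{A_0}\varphi=\eta_{0,\theta}$. By (F1), $\|\varphi\|_{C^3(B_1)}\le C_\theta$. Since $\int\eta=0$, (F1) also gives $\|\varphi\|_{C^4(B_1\setminus B_{1/2})}\le C\theta$.

Fix $\xi\in C_c^\infty(B_1)$ equal to $1$ on $B_{1/2}$. Then $\Lop_{A_0}(\xi\varphi)=\eta_{0,\theta}+\tilde\eta$, where $\tilde\eta\in C_c^\infty(B_1)$, $\int\tilde\eta=0$ and $\|\tilde\eta\|_{C^3}\le C_0\theta$. Now \eqref{decay} follows from the identity
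\[
\int\eta_{0,\theta}\,d\mu=-\int\tilde\eta\,d\mu+\int\tr\big((A_0-A)D_X^2(\xi\varphi)\big)\,d\mu+\int\xi\varphi\,\nu.
\]

\smallskip
\emph{Step 3.} Let $I(r)=\int a_r^2/w_r\,dz$. Since $a_r\le Cw_r$, we have $I\le C$. If $0\le a\le y+e$, then $a^2\le y^2+2ae$. Apply this to \eqref{decay} and use $w_{\theta r}\ge\theta w_r$ to obtain
\[
I(\theta r)\le2C_0^2\theta I(r)+C_\theta\int\frac{b_r^2}{w_r}\,dz+C_\theta r^2\|\nu\|_{L^1}.
\]
Fix $\theta$ with $2C_0^2\theta\le1/2$. Integrate over $(\e,1)$ against $dr/r$, absorb the first term on the right, and let $\e\to0$. By \eqref{bessel},
\begin{equation}\label{square}
\int_0^1I(r)\frac{dr}r\le C(1+\|\nu\|_{L^1}).
\end{equation}

\smallskip
\emph{Step 4.} Put $[\eta]_r(z)=\int\eta_{\zeta,r}(z)\,d\mu(\zeta)$. Then $m_r=[\phi]_r$, and $|[\eta]_r|\le C_\eta a_r$ whenever $\eta\in C_c^\infty(B_1)$ has mean zero. We have
\[
rX_im_r=[X_i\phi]_r,\qquad r^2\partial_tm_r=[\partial_t\phi]_r,
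\]
\[
-r\partial_rm_r=\Big[\sum_iX_i(x_i\phi)+2\partial_t(t\phi)\Big]_r=\sum_irX_i[x_i\phi]_r+2r^2\partial_t[t\phi]_r.
\]
All the functions in brackets here have mean zero, because $\phi$ is even. Moreover $r\partial_rw_r=w_r-m_r=r\int_r^\infty\partial_sm_s\,ds/s$. Therefore
\[
r|\nabla_Xw_r|+r^2|\partial_tw_r|+|w_r-m_r|\le C\bar a_r,\qquad \bar a_r:=\int_r^\infty\frac rs\,a_s\frac{ds}s.
\]
Let $E(r)=\int m_r\log w_r$. Integrating by parts and using $\int(w_r-m_r)=0$, we find
\[
rE'(r)=\int\frac{\sum_i[x_i\phi]_r\,rX_iw_r+2[t\phi]_r\,r^2\partial_tw_r-(w_r-m_r)^2}{w_r}\,dz.
\]
By the Cauchy--Schwarz inequality, $\bar a_r^2\le2\int_r^\infty(r/s)^{3/2}a_s^2\,ds/s$. Together with \eqref{w}, this gives
\[
|rE'(r)|\le CI(r)+C\int_r^\infty\Big(\frac rs\Big)^{1/2}I(s)\frac{ds}s.
\]
Since $E(1)\le C$ and $I\le C$, \eqref{square} yields $E(r)\le C(1+\|\nu\|_{L^1})$ for $r\le1$. Finally, $m_r\le Cw_r$ implies $\int m_r\log m_r\le E(r)+C$. Let $r\to0$.
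\end{proof}

\begin{Lemma}\label{lem:density}
There is a structural $\e_0\in(0,1)$ with the following property. If $v\in C^2(B_2)$, $v\ge0$, $\Lop_Av\le0$ and $v(0)<1/2$, then $|\{v\le1\}\cap B_1|\ge\e_0|B_1|$.
\end{Lemma}

\begin{proof}
Each $z_0$ has a neighborhood where $\tr(A(z_0)D_X^2v)\le1$. A partition of unity thus gives a smooth $\tilde A$, with values in $M_n(\lambda,\Lambda)$, such that $\Lop_{\tilde A}v\le1$ near $\overline{B_1}$.

Let $D=\{z\in B_1:v+\rho^4<1\}$. Start the diffusion $Z$ generated by $\Lop_{\tilde A}$ at $0$, let $T$ be its exit time from $D$, and let $\mu$ be its expected occupation measure up to time $T$. It\^o's formula applied to $|x|^2$ shows that $\mathbb ET<\infty$, and then
\begin{equation}\label{ito}
\int\Lop_{\tilde A}\varphi\,d\mu=\mathbb E\varphi(Z_T)-\varphi(0)\qquad\text{for }\varphi\in C^2(B_2).
\end{equation}
The choice $\varphi=v+\rho^4$ gives $\mu(\overline D)=\mathbb ET\ge c>0$.

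With $\phi$ as in the previous proof, put
\[
m(z)=\frac1{\mathbb ET}\int\phi_{0,\e}(z\circ y^{-1})\,d\mu(y),\qquad M(z)=\frac1{\mathbb ET}\int\phi_{0,\e}(z\circ y^{-1})\tilde A(y)\,d\mu(y).
\]
Applying \eqref{ito} to the left translates of a test function, we get $\|\sum X_iX_jM_{ij}\|_{L^1}\le2/c$. Jensen's inequality and Proposition \ref{prop:entropy} give $-\log|\operatorname{supp}m|\le\int m\log m\le C$. Letting $\e\to0$, we conclude that $|\overline D|\ge e^{-C}$. Since $\overline D\subset\{v\le1\}\cap\overline{B_1}$, the lemma follows.
\end{proof}

The passage to sets of small measure is the covering argument of Krylov and Safonov \cite{KS}.

\begin{Theorem}[Growth Lemma]\label{thm:growth}
Let $U\subset B_1$ be open and connected, $K\subset U$ compact, and $\sigma>0$. There is $c=c(n,\lambda,\Lambda,U,K,\sigma)>0$ with the following property. If $F,\ell\ge0$ are constants, $v\in C^2(U)$, $v\ge0$, $\Lop_Av\le F$ and $|\{v\ge\ell\}\cap K|\ge\sigma$, then
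\[
v\ge c\ell-\frac F{4n\lambda}\qquad\text{on }K.
\]
\end{Theorem}

\begin{proof}
Adding $F(1-|x|^2)/(4n\lambda)$ and normalizing, we may assume $F=0$ and $\ell=1$. Put $\e_1=2^{-Q-1}\e_0$. Apply Lemma \ref{lem:density} on the balls $B_{r/2}(y)$ with $y\in B_{r/2}(z)$, and then Lemma \ref{lem:spread}. This gives a structural $c_1\in(0,1)$ such that, for $B_{4r}(z)\subset U$ and $l>0$,
\begin{equation}\label{ink}
|\{v>l\}\cap B_r(z)|\ge(1-\e_1)|B_r|\quad\Longrightarrow\quad v>c_1l\ \text{ on }B_r(z).
\end{equation}
Choose $N$ with $(1+5^{-Q}\e_1)^N\sigma>|U|$. Choose $\varrho>0$ so that $K_j=\{d(\cdot,K)\le j\varrho\}$ lies in $U$ for $j\le N+4$. Let $E_j=\{v>c_1^j/2\}\cap K_j$.

If $|E_j\cap B_\varrho(z)|\ge(1-\e_1)|B_\varrho|$ for some $j<N$ and $z\in E_j$, then \eqref{ink} and Lemma \ref{lem:spread} finish the proof. Otherwise, for each $j<N$, almost every $z\in E_j$ is the center of a ball of radius less than $\varrho$ in which $E_j$ has density exactly $1-\e_1$. These balls lie in $E_{j+1}$ by \eqref{ink}. Vitali's lemma gives $|E_{j+1}\setminus E_j|\ge5^{-Q}\e_1|E_j|$. Hence $|E_N|>|U|$, which is impossible.
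\end{proof}

Applying the theorem to $\sup u-u$ or to $u-\inf u$, we obtain
\begin{equation}\label{osc}
\osc_{B_{r/2}(z)}u\le(1-c)\osc_{B_r(z)}u+Cr^2\sup_{B_r(z)}|\Lop_Au|.
\end{equation}
In particular, a family of functions for which $u$ and $\Lop_Au$ are uniformly bounded is locally equicontinuous.

\section{Second Order Expansions at Characteristic Points}\label{sec:exp}

Fix a symmetric matrix $H$, and let $h$ and $\Gamma_H$ be as in \eqref{model}. Note that $\Lop_Ah=-\tr(AH)$. A \emph{Dini modulus} is a non-decreasing function $\omega:[0,1]\to[0,1]$ with $\int_0^1\omega(s)\,ds/s<\infty$. In this section $C,c$ depend only on $n,\lambda,\Lambda,H$, while $C'$ may also depend on $\omega$.

\begin{Definition}\label{def:adm}
Let $\Omega\subset B_1$ be open and $u\in C^2(\Omega)\cap C(\overline\Omega)$. We call $(\Omega,u)$ an \emph{$(H,\omega)$-admissible pair} for $\Lop_A$ if
\[
B_1\cap\{h>\rho^2\omega(\rho)\}\subset\Omega\subset\{h>-\rho^2\omega(\rho)\},
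\]
\[
|u|\le1\ \text{ and }\ |\Lop_Au|\le\omega(\rho)\ \text{ in }\Omega,\qquad |u|\le\rho^2\omega(\rho)\ \text{ on }\partial\Omega\cap B_1.
\]
\end{Definition}

No regularity of $\partial\Omega$ is required. The remainders will be measured by
\[
\omega_\alpha(r):=r^\alpha+\int_0^1\min\{1,(r/s)^\alpha\}\,\omega(s)\frac{ds}s .
\]
This tends to $0$ with $r$. It is $O(r^{\min\{\alpha,\beta\}})$ if $\omega(r)=O(r^\beta)$ and $\beta\ne\alpha$. If $r_j=\theta^jr$ with $\theta\in(0,1)$, and $Y_j\ge0$, summing geometric series shows that
\begin{equation}\label{sum}
Y_{j+1}\le\theta^\alpha Y_j+O(\omega(r_j))\quad\Longrightarrow\quad\sum_{i\ge j}\big(Y_i+\omega(r_i)\big)=O(\omega_\alpha(r_j)).
\end{equation}

\subsection{Barriers and Iteration}
The horizontal gradient of $h$ may vanish for $x$ in a non-trivial subspace. The following barrier is designed to allow for this.

\begin{Lemma}\label{lem:barrier}
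There are a quartic form $\Phi_0(x)\ge\frac34|x|^4$ and $K_0>0$, depending only on $n,\lambda,\Lambda,H$, such that $\Phi=\Phi_0-K_0h^2$ satisfies $\Lop_A\Phi\le-2K_0h\,\Lop_Ah$ for every $A$.
\end{Lemma}

\begin{proof}
Let $p=\nabla_Xh=(2\J-H)x$. The matrix $2\J-H$ is non-zero, so $\Lop_A|p|^2\ge c$. Consequently
\[
\Lop_A|x|^4\le C|x|^2,\qquad\Lop_A(|x|^2|p|^2)\ge c|x|^2-C|p|^2,\qquad\Lop_A|p|^4\le C|p|^2.
\]
Take $\Phi_0=|x|^4-K_1|x|^2|p|^2+K_1^2|p|^4\ge\frac34|x|^4$. For $K_1$ large, $\Lop_A\Phi_0\le C|p|^2$. Since $\Lop_A(h^2)\ge2h\Lop_Ah+2\lambda|p|^2$, it remains to take $K_0$ large.
\end{proof}

Fix $\tau\in(0,1/4)$ so small that $4K_0\tau\le1$ and $\Phi\ge2\tau$ on $\partial B_{1/2}\cap\{|h|\le\tau\}$. Put
\[
N=2/\tau,\qquad\K=\overline{B_{1/2}}\cap\{h\ge\tau\},
\]
and fix $\theta_0\in(0,1/2]$ with $|h|<\tau$ on $B_{\theta_0}$. The set $\Gamma_H$ is connected and dilation invariant, so $\Gamma_H\cap B_1$ is connected. Fix a connected open set $U$ with $\K\subset U\Subset\Gamma_H\cap B_1$, and $r_0\in(0,1]$ with $\omega(r_0)<\inf_Uh$.

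For an admissible pair, write
\[
u_r=r^{-2}u\circ\delta_r,\qquad\Omega_r=B_1\cap\delta_{1/r}\Omega.
\]
If $r\le r_0$, then $U\subset\Omega_r\subset\{h>-\tau\}$ and $|\Lop_Au_r|\le\omega(r)$. On $\partial\Omega_r\cap B_1$, both $|h|$ and $|u_r|$ are at most $\omega(r)$.

\begin{Lemma}\label{lem:step}
Let $(\Omega,u)$ be admissible, $r\le r_0$, $M\in\R$ and $\eta,s\ge0$. Suppose
\[
u_r\le Mh+\eta\ \text{ in }\Omega_r,\qquad u_r\le Mh+\eta-s\ \text{ on }\K.
\]
Assume either that $|\tr(AH)|\le\omega(\rho)$, or that $\tr(AH)\ge-\omega(\rho)$ and $M\ge2s$. Then, for $0<\theta\le\theta_0$,
\[
u_{\theta r}\le(M+N\eta-s)h+C\theta^2(\eta+s)+C\theta^{-2}\omega(r)(1+|M|+\eta+s)\quad\text{in }\Omega_{\theta r}.
\]
\end{Lemma}

\begin{proof}
Let $E=\omega(r)(1+|M|+\eta+s)$. On $S=\Omega_r\cap B_{1/2}\cap\{h<\tau\}$ consider
\[
V=Mh+N\eta(\Phi+h)+s(\Phi-h).
\]
On $\overline S$ we have $|h|\le\tau$, and hence $\Phi\ge-|h|/4$. The boundary of $S$ has three parts.
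\begin{itemize}
\item Where $h=\tau$, we have $N(\Phi+h)\ge1$ and $\Phi-h\ge-1$, so $u_r\le V$.
\item On $\partial B_{1/2}$, we have $\Phi\pm h\ge\tau$, so $u_r\le V$.
\item On $\partial\Omega_r$, we have $|h|,|u_r|\le\omega(r)$, so $u_r\le V+CE$.
\end{itemize}
By Lemma \ref{lem:barrier},
\[
\Lop_AV\le\big[M+N\eta(1-2K_0h)-s(1+2K_0h)\big]\Lop_Ah.
\]
The bracket is bounded by $C(|M|+\eta+s)$, and it is non-negative if $M\ge2s$. In either case $\Lop_AV\le CE$. By \eqref{MP},
\[
u_r\le V+CE\le(M+N\eta-s)h+C(\eta+s)\rho^4+CE\quad\text{in }S.
\]
Restrict this inequality to $B_\theta$ and rescale.
\end{proof}

\begin{Lemma}\label{lem:onesided}
Let $(\Omega,u)$ be admissible and $\tr(AH)\ge-\omega(\rho)$. Suppose $u_r\le Mh+\eta$ in $\Omega_r$ for some $r\le r_0$ and $M,\eta\ge0$. Then
\[
u\le M'h+O(\rho^2\omega_{3/2}(\rho))\ \text{ in }\Omega,\qquad 1\le1+M'\le(1+M+2N\eta)\,\Pi(r),
\]
where $\Pi(r)\to1$ as $r\to0$. The function $\Pi$ depends only on $n,\lambda,\Lambda,H,\omega$, and the implied constant only on these and on $r,M,\eta$.
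\end{Lemma}

\begin{proof}
Fix $\theta\le\theta_0$ with $C\theta^2\le\theta^{3/2}\le1/2$. Lemma \ref{lem:step} with $s=0$ gives $u_{\theta^jr}\le M_jh+\eta_j$, where $M_0=M$, $\eta_0=\eta$ and
\[
M_{j+1}=M_j+N\eta_j,\qquad\eta_{j+1}=\theta^{3/2}\eta_j+C\omega(\theta^jr)(1+M_j+\eta_j).
\]
The quantity $Z_j=1+M_j+2N\eta_j$ satisfies $Z_{j+1}\le(1+C\omega(\theta^jr))Z_j$. Thus $Z_j\le Z_0\Pi(r)$ with $\Pi(r)=\prod_j(1+C\omega(\theta^jr))$. Take $M'=\lim M_j$ and apply \eqref{sum} to $\eta_j$.
\end{proof}

We can now prove the expansion. Part (b) adapts Krylov's boundary iteration, as does \cite{AT}. Part (a) is modeled on the monotone slope argument of \cite{LW}.

\begin{Theorem}\label{thm:main}
Let $0<\lambda\le\Lambda$ be arbitrary, let $\omega$ be a Dini modulus, and let $(\Omega,u)$ be an $(H,\omega)$-admissible pair for $\Lop_A$.
\begin{enumerate}
\item[(a)] If $\tr(AH)\ge-\omega(\rho)$ in $\Omega$, then $|u|\le C'\rho^2$, the derivative $a=\partial_tu(0)$ exists, and $u=ah+o(\rho^2)$ as $z\to0$ in $\Omega$.
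\item[(b)] If $|\tr(AH)|\le\omega(\rho)$ in $\Omega$, in particular if $H=0$, then
\begin{equation}\label{rate}
|u-ah|\le C'\rho^2\omega_\alpha(\rho)\qquad\text{in }\Omega,
\end{equation}
where $\alpha\in(0,1)$ depends only on $n,\lambda,\Lambda,H$.
\item[(c)] If $\tr(AH)\ge c_0>0$ in $\Omega$, then \eqref{rate} holds with $a=0$, and with $\alpha$ and $C'$ depending also on $c_0$.
\end{enumerate}
\end{Theorem}

\begin{proof}
(a) Apply Lemma \ref{lem:onesided} to $\pm u$ with $r=r_0$, $M=0$ and $\eta=r_0^{-2}$. It shows that $|u|\le C'\rho^2$ and that
\[
a^\pm:=\inf\{M\ge0:\ \pm u\le Mh+o(\rho^2)\}
\]
are finite. Since $|h|\le C\rho^2$, we have $\pm u_r\le a^\pm h+\eta(r)$ in $\Omega_r$, where $0\le\eta(r)\to0$.

We claim that if $a^+>0$, then $u_r\to a^+h$ locally uniformly in $\Gamma_H\cap B_1$. Suppose not. By \eqref{osc}, there are $r_j\to0$ and a fixed ball, compactly contained in $\Gamma_H\cap B_1$, on which the non-negative functions
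\[
v_j=a^+h+\eta(r_j)-u_{r_j}
\]
are bounded below by a positive constant. Also $\Lop_Av_j\le(1+a^+)\omega(r_j)$. Apply Theorem \ref{thm:growth} in a connected open set, compactly contained in $\Gamma_H\cap B_1$, which contains $\K$ and the closure of this ball. We obtain a fixed $s\in(0,a^+/2]$ with $v_j\ge s$ on $\K$ for large $j$. For fixed $\theta\le\theta_0$, Lemma \ref{lem:step} gives
\[
u_{\theta r_j}\le(a^+-s+N\eta(r_j))h+C\theta^2s+o(1).
\]
Apply Lemma \ref{lem:onesided} at the scale $\theta r_j$ and let $j\to\infty$. The result is $a^+\le a^+-s+2NC\theta^2s$, which is false for small $\theta$. This proves the claim.

The claim also applies to $-u$. So at most one of $a^\pm$ is positive, and with $a=a^+-a^-$ we have $u_r\to ah$ locally uniformly in $\Gamma_H\cap B_1$. For any $\sigma>0$, the one-sided bounds give $|u_r-ah|\le C'\sigma+o(1)$ on $\Omega_r\cap\{h\le\sigma\}$. Therefore $\sup_{\Omega_r\cap B_{1/2}}|u_r-ah|\to0$. Restricting to the $t$-axis identifies $a$ with $\partial_tu(0)$.

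\smallskip
(b) Let $r_j=\theta^jr_0$, with $\theta\le\theta_0$ to be chosen. We construct $m_j\le M_j$ and $\eta_j\ge0$ such that
\[
m_jh-\eta_j\le u_{r_j}\le M_jh+\eta_j\quad\text{in }\Omega_{r_j},
\]
starting from $m_0=M_0=0$ and $\eta_0=r_0^{-2}$. Put
\[
D_j=M_j-m_j,\qquad Y_j=D_j+4N\eta_j,\qquad E_j=\omega(r_j)(1+|M_j|+Y_j).
\]
The functions $M_jh+\eta_j-u_{r_j}$ and $u_{r_j}-m_jh+\eta_j$ are non-negative, and each satisfies $\Lop_Av\le E_j$. Their sum is at least $\tau D_j$ on $\K$, so one of them is at least $\tau D_j/2$ on half of $\K$. By Theorem \ref{thm:growth}, that one is at least $cD_j-CE_j$ on $\K$, where $c\in(0,1/2)$.

Apply Lemma \ref{lem:step} to $u$ and to $-u$ with $\eta=\eta_j+CE_j$. Take $s=cD_j$ on the side just selected and $s=0$ on the other. This produces the next bounds, with
\begin{gather*}
D_{j+1}=(1-c)D_j+2N(\eta_j+CE_j),\qquad\eta_{j+1}\le C\theta^2Y_j+C\theta^{-2}E_j,\\
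|M_{j+1}-M_j|\le C_1(Y_j+E_j).
\end{gather*}
Hence $Y_{j+1}\le(1-c+C\theta^2)Y_j+C\theta^{-2}E_j$. Fix $\theta$ with $C\theta^2\le c/2$, and define $\alpha$ by $\theta^\alpha=1-c/2$.

The quantity $Z_j=1+|M_j|+2C_1Y_j/c$ satisfies $Z_{j+1}\le(1+C\omega(r_j))Z_j$, so it is bounded. Thus $E_j\le C'\omega(r_j)$. By \eqref{sum}, $M_j$ converges to some $a$, and $|M_j-a|+Y_j\le C'\omega_\alpha(r_j)$. This is \eqref{rate}.

\smallskip
(c) Let $W=(h+\sigma\rho^2)\rho^{2\alpha}$. By \eqref{radial}, $\Lop_AW\le\rho^{2\alpha}(-c_0+C\sigma+C\alpha)\le0$ in $\Omega$ once $\sigma,\alpha>0$ are small. If $\omega(r)\le\sigma/2$, then $W\ge\frac\sigma2\rho^{2+2\alpha}$ in $\Omega_r$. With $Y(r)=\sup_{\Omega_r}|u_r|$, \eqref{MP} gives $|u_r|\le\frac2\sigma Y(r)W+C\omega(r)$. Therefore
\[
Y(\theta r)\le C\sigma^{-1}\theta^{2\alpha}Y(r)+C\theta^{-2}\omega(r).
\]
Choose $\theta$ with $C\sigma^{-1}\theta^\alpha\le1$ and apply \eqref{sum}.
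\end{proof}

After a dilation and a normalization, the case $H=0$, $\Omega=B_1^+$, $\omega(r)=r^2$ of part (b) gives \cite[Theorem 6.7]{AT} for every ellipticity ratio.

\subsection{Necessity of the Hypotheses}
The conditions on $H$ are needed already in the model domain and with zero data.

\begin{Corollary}\label{cor:iff}
Fix $\lambda<\Lambda$ and $H$. Consider all operators \eqref{operator} and all solutions of $\Lop_Au=0$ in $\Gamma_H\cap B_1$, continuous up to the boundary, with $|u|\le1$ and $u=0$ on $\partial\Gamma_H\cap B_1$.
\begin{enumerate}
\item[(i)] Every such $u$ has an expansion $ah+o(\rho^2)$ if and only if $\mathcal M^-(H)\ge0$.
\item[(ii)] The estimate $|u-ah|\le C\rho^{2+\alpha}$ holds with $C,\alpha>0$ independent of $A$ and $u$ if and only if $H=0$ or $\mathcal M^-(H)>0$.
\end{enumerate}
\end{Corollary}

\begin{proof}
Sufficiency follows from Theorem \ref{thm:main}.

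If $\mathcal M^-(H)<0$, choose a constant $A$ with $\tr(AH)<0$. By \eqref{radial}, $h\rho^{-\e}$ is a subsolution for small $\e>0$. The solution with the same boundary values exists by (F2), and satisfies $u(0,t)\ge t^{1-\e/2}$. After normalization it violates both statements.

Suppose $\mathcal M^-(H)=0$ and $H\ne0$. Since $\lambda<\Lambda$, for each small $\e>0$ there is a constant $A_\e\in M_n(\lambda,\Lambda)$ with $\tr(A_\e H)=\e$. Let $u_\e$ be the corresponding solution with boundary values $h$. Then $|u_\e-h|\le C\e$ by \eqref{MP}, while $\partial_tu_\e(0)=0$ by Theorem \ref{thm:main}(c). A uniform estimate would give $h=O(\rho^{2+\alpha})$ in the limit, which is false.
\end{proof}

\begin{Example}\label{ex:dini}
Let $\omega:[0,1]\to[0,1]$ be continuous, concave and non-decreasing, with $\omega(0)=0$ and $\int_0^1\omega(s)\,ds/s=\infty$. Put
\[
\bar\omega(r)=\frac1r\int_0^r\omega,\qquad G(r)=\int_r^1\bar\omega(s)\frac{ds}s,\qquad\psi(x)=\int_0^{|x|}s\bar\omega(s)\,ds.
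\]
Then $\omega/2\le\bar\omega\le\omega$ and $0\le r\bar\omega'\le\omega$. Hence $G(0^+)=\infty$, $G(r)\le\log(1/r)$, $\psi\in C^2$, $0\le\psi\le|x|^2\omega(|x|)$ and $\Delta\psi\ge\omega(|x|)$. Concavity gives $\omega(\rho)|x|^2/\rho^2\le\omega(|x|)$. For small $\e>0$, \eqref{radial} now shows that
\[
|\Delta_X(tG(\rho))|\le C\omega(|x|),\qquad\Delta_X\big(\psi+\e tG(\rho)\big)\ge0,\qquad\Delta_X\big((t+\psi)e^{\e G(\rho)}\big)\ge0.
\]
The first function vanishes on $\{t=0\}$ and has a source term of size $\omega$. The harmonic function in $B_1^+$ with the boundary values of the second equals $\psi$ on $\{t=0\}$. The harmonic function in $B_1\cap\{t>-\psi\}$ with the boundary values of the third vanishes on $\{t=-\psi\}$. In all three cases $u(0,t)/t\to\infty$. So the Dini condition is needed separately for the source term, the boundary values and the domain.
\end{Example}

\begin{Example}\label{ex:ratio}
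Let $n\ge2$, $\gamma,\e\in(0,1)$ and $\zeta_j=x_j+ix_{n+j}$. Put
\[
W=(\e^2+|\zeta_1|^2+|\zeta_2|^2)^{\gamma/2-1},\qquad v=(|\zeta_1|^2-|\zeta_2|^2)W.
\]
For $j=1,2$, let $e_j(x)$ be a unit vector in the $\zeta_j$-plane orthogonal to $\zeta_j$. One computes
\[
\langle D^2v\,e_1,e_1\rangle\ge\gamma W,\qquad\langle D^2v\,e_2,e_2\rangle\le-\gamma W,\qquad|\Delta v|\le CW,
\]
with $C$ absolute. We can therefore choose $a_j(x)\in[0,C/\gamma]$ so that $A=\mathbb I_{2n}+\sum_ja_je_j\otimes e_j$ satisfies $\tr(AD^2v)=0$. Since $\nabla v$ is orthogonal to $\J x$, $e_1$ and $e_2$, the function $u=tv$ solves $\Lop_Au=0$, and $\partial_tu(0)=0$. As $\e\to0$, $u$ tends to a non-zero function which is homogeneous of degree $2+\gamma$. Thus for $H=0$ and $\Lambda/\lambda\ge1+C/\gamma$, the exponent in \eqref{rate} cannot exceed $\gamma$.
\end{Example}

\section{The Optimal Exponent for the Sub-Laplacian}\label{sec:sharp}

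The separation of variables below is classical \cite{GK}, and its use at characteristic points goes back to Jerison \cite{J2}. The resulting eigenvalue problem is not self-adjoint. Our task is to locate its first eigenvalue beyond the degree $2$, among all angular modes.

\subsection{Homogeneous Solutions}
For $\re k\ge0$ put
\[
I(k)=\int_0^1\tau^k(1-\tau^2)^{n/2-1}d\tau=\frac{\Gamma(\frac{k+1}2)\Gamma(\frac n2)}{2\Gamma(\frac{k+n+1}2)}\ne0,
\]
so that $R(k)=I(k+1)/I(k)$.

\begin{Lemma}\label{lem:root}
Equation \eqref{root} has exactly one root $k_n$ with $0\le\re k\le1$. It is simple, and $0<\re k_n<1$, $\im k_n>0$.
\end{Lemma}

\begin{proof}
Euler's product gives
\[
R(k)=\prod_{j\ge0}\frac{(k+1+2j)(k+n+2+2j)}{(k+2+2j)(k+n+1+2j)}.
\]
Let $\re k\ge0$ and $\im k>0$. The function $\vartheta(c)=\arg(k+c)$ is positive, decreasing and strictly convex for $c>0$. So the argument of the $j$-th factor lies strictly between $0$ and $\vartheta(1+2j)-\vartheta(2+2j)$. Summing, we get $0<\arg R(k)<\vartheta(1)<\pi/2$. For real $k\ge0$ we have $0<R(k)<1$. By conjugation, $\re R>0$ and $R\neq1$ whenever $\re k\ge0$.

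Equation \eqref{root} is equivalent to $-e^{-i\pi k}=(1+R)/(1-R)$. The right side has modulus greater than $1$, so every root with $\re k\ge0$ has $\im k>0$. On the closed first quadrant define, with the principal logarithm,
\[
F(k)=1+\frac i\pi\log\frac{1+R(k)}{1-R(k)}.
\]
Then $F$ is continuous and $\im F>0$. Also $0<\re F<1$ if $\im k>0$, and $\re F=1$ if $k$ is real. The equation becomes $e^{i\pi k}=e^{i\pi F(k)}$, so its roots in the strip are exactly the fixed points of $F$.

By Stirling's formula $1-R(k)\sim n/(2k)$, and hence $\im F(k)=O(\log|k|)$ for large $k$. Thus $F$ maps $[0,1]+i[0,L]$ into itself for large $L$, and Brouwer's theorem gives a fixed point. Every fixed point has $\im k>0$ and $0<\re k<1$. Finally, $F$ is a holomorphic self-map of the open quadrant which is not onto. By the Schwarz lemma the fixed point is unique, and $|F'|<1$ there. So the root is simple.
\end{proof}

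Let $\mathcal H_{p,q}$ be the space of harmonic polynomials of bidegree $(p,q)$ in $(\zeta,\bar\zeta)$, where $\zeta_j=x_j+ix_{n+j}$. These spaces give an orthogonal decomposition of $L^2(S^{2n-1})$. For $n=1$ they are trivial unless $pq=0$. Put
\[
m=n+p+q,\qquad\ell=p-q,\qquad s=|x|^2.
\]
We have $\Delta_X=\Delta_x+4\langle\J x,\nabla_x\rangle\partial_t+4|x|^2\partial_t^2$. So for $0\ne P\in\mathcal H_{p,q}$, the function $P(x)g(s,t)$ is $\Delta_X$-harmonic for $x\neq0$ exactly when
\begin{equation}\label{geq}
s(g_{ss}+g_{tt})+mg_s+i\ell g_t=0.
\end{equation}
If $u$ is harmonic in $\Hn_+$, its orthogonal projection onto $P$ over the spheres $|x|=\mathrm{const}$ has this form. We call it the \emph{$P$-component} of $u$. The factor $g$ is locally bounded up to $s=0$ for $t>0$, because $u$ is smooth and $P$ is orthogonal on spheres to all polynomials of lower degree.

Write $(s,t)=\varrho(\sin\theta,\cos\theta)$. For $g=\varrho^kG(\theta)$, equation \eqref{geq} becomes
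\begin{equation}\label{Geq}
G''+(m\cot\theta-i\ell)G'+(k^2+mk+i\ell k\cot\theta)G=0.
\end{equation}
The indices at $\theta=0$ are $0$ and $1-m$. So the solutions bounded near $0$ form a one-dimensional space, and they are analytic on $[0,\pi/2]$. The corresponding functions $g$ are the multiples of
\begin{equation}\label{gk}
g_k(s,t)=\int_{-1}^1(t+is\tau)^k(1-\tau)^{n/2+p-1}(1+\tau)^{n/2+q-1}d\tau.
\end{equation}
Indeed, $g_k(0,1)>0$, and one integration by parts in $\tau$ verifies \eqref{geq}. The function $Pg_k$ is $\delta_r$-homogeneous of degree $\kappa=p+q+2k$. It vanishes on $\{t=0,\ x\ne0\}$ exactly when $g_k(1,0^+)=0$.

\begin{Proposition}\label{prop:spectrum}
Suppose $\mathcal H_{p,q}\ne\{0\}$, $2\le\re\kappa\le3$ and $g_k(1,0^+)=0$. Then $(p,q,k)$ is one of
\[
(0,0,1),\qquad(0,1,k_n),\qquad(1,0,\bar k_n).
\]
In each of these cases $k$ is a simple zero of $k\mapsto g_k(1,0^+)$. Moreover, the bounds \eqref{alphan} hold.
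\end{Proposition}

\begin{proof}
For $\re k>0$, formula \eqref{gk} gives
\[
g_k(1,0)=\begin{cases}2I(k)\cos\frac{\pi k}2,&(p,q)=(0,0),\\[2pt]
2I(k)\big(\cos\frac{\pi k}2+iR(k)\sin\frac{\pi k}2\big),&(p,q)=(0,1).\end{cases}
\]
The mode $(1,0)$ is conjugate to $(0,1)$. With Lemma \ref{lem:root}, this settles the cases $p+q\le1$.

Now let $p+q\ge1$, $\re\kappa>0$, and let $G\not\equiv0$ be a bounded solution of \eqref{Geq} with $G(\pi/2)=0$. Put
\[
Y=e^{-i\ell\theta/2}(\sin\theta)^{(m-1)/2}G,\qquad\nu=\frac{\kappa+n}2,\qquad\mu=\frac12\sqrt{(n-1+2p)(n-1+2q)},
\]
and $y=\cot\theta$. Then \eqref{Geq} turns into
\[
Y''+yY'-\frac{\mu^2}{\sin^2\theta}Y+\Big[\Big(\nu+\frac{i\ell y}2\Big)^2-\frac14\Big]Y=0.
\]
All integrals below are over $(0,\pi/2)$ against $\sin\theta\,d\theta$, and we normalize $\int|Y|^2=1$. Multiply by $\bar Y$, integrate, and take real parts. There are no boundary terms, since $m\ge2$ and $Y(\pi/2)=0$. We obtain
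\[
(\re\nu)^2-\frac14=\int|Y'|^2+\int\Big[\frac{\mu^2}{\sin^2\theta}+\Big(\im\nu+\frac{\ell y}2\Big)^2\Big]|Y|^2.
\]
Let $W(\theta)$ be real and smooth, with at most simple poles at the endpoints. Expanding $\int|Y'-WY|^2\ge0$ gives
\[
\int|Y'|^2\ge\int\mathcal R(W)|Y|^2,\qquad\mathcal R(W):=-W'-yW-W^2.
\]
For $W=\mu y-1/y$ we have $\mathcal R(W)=(\mu+1)(\mu+2)-\mu^2/\sin^2\theta$. Hence $\re\nu\ge\mu+3/2$, that is,
\begin{equation}\label{lower}
\re\kappa\ge3-n+\sqrt{(n-1+2p)(n-1+2q)},
\end{equation}
with strict inequality if $\ell\ne0$. Applied to $(0,1,k_n)$, this gives the lower bound in \eqref{alphan}. The upper bound is in Lemma \ref{lem:root}. If $n\ge2$ and $p+q\ge2$, the product under the root is at least $(n-1)(n+3)>n^2$, so $\re\kappa>3$.

It remains to treat $n=1$ and $p+q\ge2$. Here $\mu=0$ and $|\ell|\ge2$, so $(\im\nu+\ell y/2)^2\ge(y-c)^2$ with $c=\max\{0,-2\im\nu/\ell\}$. Take
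\[
W=y-\frac1y-\frac{5cy}{7+6y}.
\]
Using $y'=-(1+y^2)$, one finds
\begin{equation}\label{certificate}
\mathcal R(W)+(y-c)^2=5+\frac{c^2(49+84y+11y^2)-c(105+158y+98y^2-18y^3)}{(7+6y)^2}.
\end{equation}
Since $18y^2-54y+41>0$, the cubic in \eqref{certificate} is at most $105+199y+44y^2$. Taking the discriminant in $c$, we see that \eqref{certificate} exceeds $15/4$ provided that
\begin{multline*}
5(7+6y)^2(49+84y+11y^2)-(105+199y+44y^2)^2\\=980-630y-2046y^2+2228y^3+44y^4
\end{multline*}
is positive. For $0\le y\le1$ this polynomial is at least $350-2046y^2(1-y)\ge350-2046\cdot\frac4{27}>0$. For $y\ge1$ it is at least $980-630y+182y^2>0$. Therefore $\re\nu>2$, and again $\re\kappa>3$.
\end{proof}

\subsection{The Sharp Expansion}
For $j=1,\dots,n$ define
\[
U_j(x,t)=(x_j-ix_{n+j})\int_{-1}^1(t+i\tau|x|^2)^{k_n}(1+\tau)(1-\tau^2)^{n/2-1}d\tau\qquad(t>0),
\]
and $U_j=0$ for $t\le0$. These functions are continuous, harmonic in $\Hn_+$, and homogeneous of degree $1+2k_n$. The real part of this degree is $2+\alpha_n$. Let $\mathcal U$ be the real span of their real and imaginary parts.

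\begin{Proposition}\label{prop:harmonic}
There are $C,\sigma>0$, depending only on $n$, with the following property. If a real function $u\in C(\overline{B_1^+})$ is harmonic in $B_1^+$ and vanishes on $\{t=0\}$, then there are $a\in\R$ and $\Psi\in\mathcal U$ such that, in $B_1^+$,
\[
|a|\le C\|u\|_\infty,\qquad|\Psi|\le C\|u\|_\infty\rho^{2+\alpha_n},\qquad|u-at-\Psi|\le C\|u\|_\infty\rho^{3+\sigma}.
\]
\end{Proposition}

\begin{proof}
Let $\mathcal X$ be the Banach space of complex-valued functions with the stated properties, under the supremum norm. The maps $S_ru=u\circ\delta_r$, $0<r\le1$, form a strongly continuous semigroup of contractions on $\mathcal X$. By (F3) and interior estimates, $S_{1/4}$ is compact.

The Riesz decomposition gives $\mathcal X=V\oplus V'$, where the finite-dimensional space $V$ corresponds to the eigenvalues of $S_{1/4}$ of modulus at least $4^{-3}$. Both spaces are invariant under every $S_r$. On $V'$ the spectral radius of $S_{1/4}$ is less than $4^{-3}$, so $\|S_r|_{V'}\|\le Cr^{3+\sigma}$ for some $\sigma>0$. It therefore suffices to show that $V$ lies in the span of $t$, the $U_j$ and the $\bar U_j$, and then to take real parts.

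On $V$ we have $S_r=r^{\mathcal E}$, where $\mathcal E=x\cdot\nabla_x+2t\partial_t$. The formula $u(\delta_rz)=(r^{\mathcal E}u)(z)$ for $r>1$ extends each $u\in V$ harmonically to $\Hn_+$. An eigenvalue $\kappa$ of $\mathcal E|_V$ satisfies $\re\kappa\le3$ by construction, and $\re\kappa\ge2$ by (F3). Applying Proposition \ref{prop:spectrum} to all the components of an eigenfunction, we see that it lies in the required span.

Finally, there are no Jordan blocks. Suppose $u,v\in V$ satisfy $(\mathcal E-\kappa)u=0$ and $(\mathcal E-\kappa)v=u\ne0$. After normalization, some $P$-component of $u$ equals $Pg_k$. Let $Pg$ be the $P$-component of $v$. Since $(\mathcal E-\kappa)(P\partial_kg_k)=2Pg_k$, the function $2g-\partial_kg_k$ is homogeneous of degree $k$ in $(s,t)$. It solves \eqref{geq} and is locally bounded up to $s=0$, so it is a multiple of $g_k$. Evaluating at $(1,0)$ gives $\partial_kg_k(1,0)=0$. This contradicts the simplicity of the zero.
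\end{proof}

\begin{Theorem}\label{thm:sharp}
Let $\beta\in(0,1]$, $\beta\ne\alpha_n$, and let $(\Omega,u)$ be an admissible pair for $\Delta_X$ with $H=0$ and $\omega(r)=r^\beta$. Then there is $\Psi\in\mathcal U$, equal to $0$ if $\beta<\alpha_n$, such that
\[
|\Psi|\le C\rho^{2+\alpha_n}\qquad\text{and}\qquad|u-\partial_tu(0)\,t-\Psi|\le C\rho^{2+\beta}\quad\text{in }\Omega,
\]
with $C=C(n,\beta)$. In particular,
\[
|u-\partial_tu(0)\,t|\le C\rho^{2+\min\{\beta,\alpha_n\}}\quad\text{in }\Omega.
\]
The number $\alpha_n$ cannot be replaced by a larger one, even for harmonic functions in $B_1^+$ which vanish on $\{t=0\}$.
\end{Theorem}

\begin{proof}
Lemma \ref{lem:onesided}, applied to $\pm u$, gives $|u|\le M|t|+C\rho^{2+\beta}$ in $\Omega$, with $M\le C$. Extend $u$ continuously to $\overline{B_1}$, truncating the extension so that this bound is preserved.

Let $r_j=2^{-j}$. Let $v_j$ be the harmonic function in $B_{r_j}^+$ with boundary values $\max\{-Mt,\min\{u,Mt\}\}$, so that $|v_j|\le Mt$. The estimate
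\begin{equation}\label{approx}
|u-v_j|\le Cr_j^{2+\beta}
\end{equation}
holds on $\partial B_{r_j}^+$ and on $B_{r_j}^+\cap\{t\le r_j^{2+\beta}\}$. The rest of $B_{r_j}^+$ lies in $\Omega$, so \eqref{MP} extends \eqref{approx} to all of $B_{r_j}^+$.

Put $w_0=v_0$ and $w_j=v_j-v_{j-1}$ for $j\ge1$. Then $|w_j|\le Cr_j^{2+\beta}$ in $B_{r_j}^+$. Proposition \ref{prop:harmonic}, rescaled, gives $a_j\in\R$ and $\Psi_j\in\mathcal U$ such that, in $B_{r_j}^+$,
\[
|a_j|\le Cr_j^\beta,\qquad|\Psi_j|\le Cr_j^{\beta-\alpha_n}\rho^{2+\alpha_n},\qquad|w_j-a_jt-\Psi_j|\le Cr_j^{\beta-1-\sigma}\rho^{3+\sigma}.
\]
The bound on $\Psi_j$ is a bound on its coefficients, so it holds on all of $\Hn$. If $t>0$ and $r_{L+1}\le\rho<r_L$, we sum over $j\le L$ and use \eqref{approx} to get
\[
\Big|u-\sum_{j\le L}(a_jt+\Psi_j)\Big|\le C\rho^{2+\beta}.
\]
Let $a=\sum_ja_j$. Then $\sum_{j>L}|a_j|t\le C\rho^{2+\beta}$. If $\beta>\alpha_n$, let $\Psi=\sum_j\Psi_j$, and note that $\sum_{j>L}|\Psi_j|\le C\rho^{2+\beta}$. If $\beta<\alpha_n$, then $\sum_{j\le L}|\Psi_j|\le C\rho^{2+\beta}$. This proves the expansion for $t>0$, and shows that $a=\partial_tu(0)$. On $\Omega\cap\{t\le0\}$, both $|t|$ and $|u|$ are at most $C\rho^{2+\beta}$, and $\Psi=0$.

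For optimality, take $u=\re U_1$. It vanishes on $\{t=0\}$ and on the $t$-axis, so $\partial_tu(0)=0$. Rotating the variable $\zeta_1$ multiplies $U_1$ by an arbitrary phase. Hence
\[
\sup_{B_r^+}|u|=\sup_{B_r^+}|U_1|=c\,r^{2+\alpha_n}\qquad\text{for all }r>0,
\]
with $c>0$.
\end{proof}

\end{document}
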